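\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[width=15.6cm,height=23.4cm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\mathfrak s}
\newcommand{\wt}{\mathfrak w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Pendula, Ladders, and Compactly Supported Blow-Up for Kirchhoff Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
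Two modes of a Kirchhoff equation with nearly equal frequencies exchange energy like a slow pendulum. If the remaining dynamics is chaotic, the pendulum can be steered until one mode has replaced the other. This gives a chain of hyperbolic periodic orbits along which all frequencies tend to infinity.

We construct such a chain for the classical nonlinearity and follow it with a solution that is smooth and compactly supported in space. Compact support prevents the Fourier transform from concentrating on the chosen frequencies, so an emptied mode cannot be kept empty while it is unstable. The solution therefore walks repeatedly down and up the chain, emptying the old modes again while the new ones are amplified.

It follows that the classical Kirchhoff equation, without external force, has $C_0^\infty$ data that blow up in finite time, in every dimension and every open set. The support, the energy and the lifespan can be arbitrarily small. Among real analytic nonlinearities, only those of Pohozaev give global solutions for all compactly supported smooth data.
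\end{abstract}

\section{Introduction and main result}

Let $m:[0,\infty)\to(0,\infty)$ be smooth. We consider the Cauchy problem for
\begin{equation}\label{K}
 u_{tt}-m\Bigl(\int_{\R^d}|\nabla u|^2\,dx\Bigr)\Delta u=0 .
\end{equation}
The classical equation has $m(\sigma)=1+\sigma$.

The problem is locally well posed in $H^s\times H^{s-1}$ for $s\ge3/2$ \cite{Be,AP}. Solutions are global for analytic and quasi-analytic data \cite{Be,Ni}, and for suitably lacunary data \cite{Ma}. They are also global for small data that decay at infinity, in the whole space \cite{GH,DS} and in exterior domains \cite{Ya}. If $m^{-1/2}$ is affine, a conservation law of Pohozaev gives global existence for all data in $H^2\times H^1$ \cite{Po}. For other nonlinearities these results leave open the basic case of a hyperbolic Cauchy problem: smooth, compactly supported data of arbitrary size.

Ghisi and Gobbino \cite{GGroad} showed that rescaled copies of a heteroclinic connection between two simple modes can be joined, by an external force, into a solution that blows up. In \cite{GG} they designed a nonlinearity having such a connection. Their example concerns an abstract operator with geometric spectrum. Here the force is absent, the nonlinearity is prescribed, and the solution is localized in physical space.

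\begin{theorem}[Blow-up from compactly supported data]\label{main}
Assume that $m$ is real analytic near a point $\sigma_*>0$ at which
\begin{equation}\label{hyp}
 m'(\sigma_*)\ne0,\qquad (m^{-1/2})''(\sigma_*)\ne0 .
\end{equation}
Let $d\ge1$, let $\mathcal B\subset\R^d$ be an open ball, and let $T_0>0$ and $e_0>\sigma_*$. There exist $T\in(0,T_0)$ and a real solution $u\in C^\infty([0,T)\times\R^d)$ of \eqref{K} such that, for all $t\in[0,T)$,
\begin{equation}\label{loc}
 \supp u(t)\subset\mathcal B,\qquad \|u_t(t)\|_{L^2}^2+\|\nabla u(t)\|_{L^2}^2\le e_0,
\end{equation}
and, for every $\alpha>0$ and some $c_\alpha>0$,
\begin{equation}\label{rate}
 \|u_t(t)\|_{H^\alpha}+\|\nabla u(t)\|_{H^\alpha}\ge c_\alpha(T-t)^{-\alpha}.
\end{equation}
\end{theorem}

For $m=1+\sigma$ every $\sigma_*>0$ is admissible. Hence the smallness conditions in \cite{GH,DS,Ya} can be neither dropped nor replaced by smallness of the energy, whatever decay is assumed at infinity. The theorem also covers the nonlinearity of \cite{GG}, which is analytic and nonmonotone inside each of its layers.

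\begin{corollary}\label{cor}
\textup{(a)} Under the assumptions of Theorem~\ref{main}, there are $C_0^\infty$ data that blow up in every nonempty open subset of $\R^d$, with Dirichlet or Neumann conditions, and on every flat torus.

\textup{(b)} Let $m$ be real analytic on $(0,\infty)$. Then all data in $C_0^\infty(\R^d)$ have global smooth solutions if and only if $m^{-1/2}$ is affine.
\end{corollary}

Part (a) follows by choosing a small ball and using local uniqueness. In (b), one implication is Pohozaev's theorem. For the other, if $m^{-1/2}$ is not affine, then \eqref{hyp} fails only on a discrete set.

Compact support governs the design of the proof. A wave packet of frequency $N$ supported in a fixed ball has relative spectral width at least of order $1/N$. An unstable mode can be brought to rest by tuning its initial data, but the tuning is exact for one frequency only. The rest of the packet may grow back after about $\log N$ oscillations. Smoothness, on the other hand, requires the next mode to start below every power of $1/N$, so its amplification takes much more than $\log N$ oscillations. We reconcile the two requirements by reactivating each old mode many times, until the cascade is so far above it that it has become stable.

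\subsection*{Plan of the proof}
The parameters are chosen in the following order.
\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Parameter & Meaning & Section\\
\midrule
$\eps$ & energy carried by the cascade & \ref{sec:ladder}\\
$J$ & energy of an auxiliary third mode, if needed & \ref{sec:ladder}\\
$\delta$ & size of one step in frequency & \ref{sec:move}\\
$k_0$ & index of the first stage & \ref{sec:itin}--\ref{sec:waves}\\
\bottomrule
\end{tabular}
\end{center}
Sections~\ref{sec:finite}--\ref{sec:ladder} are finite-dimensional. They construct a \emph{ladder}, that is, a chain of transverse connections from a periodic orbit to a rescaled copy of itself. Sections~\ref{sec:itin}--\ref{sec:waves} show that any ladder gives compactly supported blow-up.

Several ideas are borrowed. The use of rescaled connections with summable durations is from \cite{GGroad}. Steering slow variables by switching between hyperbolic orbits follows \cite{Moe,GT08}. Section~\ref{sec:double} uses Lerman's scattering matrix \cite{Le}, the scattering map \cite{DLS,GT17}, and the transversality--torsion mechanism \cite{CG}. The choice of frequencies in Lemma~\ref{wegner} is an elementary analogue of Wegner's estimate \cite{We}. Chaotic oscillations for the classical equation over long finite times were obtained in \cite{BGGH}.

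\section{Finite systems, links, and ladders}\label{sec:finite}

\subsection{The systems}
Rescale time so that $m(\sigma_*)=1$, and write
\[
 m_*(\sigma)=m(\sigma_*+\sigma)=1+a\sigma+b\sigma^2+O(\sigma^3),\qquad \kappa=\frac{4b-3a^2}{32}.
\]
Assumption \eqref{hyp} says that $a\ne0$ and $\kappa\ne0$. For a finite set $\Xi$ of positive frequencies, consider
\begin{equation}\label{sys}
 q_\xi'=\xi p_\xi,\qquad p_\xi'=-\xi c\,q_\xi\quad(\xi\in\Xi),\qquad c=m_*(|q|^2).
\end{equation}
This is the Kirchhoff system in the variables $(q_\xi,p_\xi)=(\xi u_\xi,u_\xi')$, with a constant background $\sigma_*$. We always work on the level
\[
 H:=|p|^2+\int_0^{|q|^2}m_*=\eps,
\]
and hyperbolicity and transversality are understood within it. If $P(t)$ is a solution, then $P(\lambda t)$ is a solution for the frequencies $\lambda\Xi$; we denote it by $\lambda P$.

A mode is \emph{active} on an orbit if it is nonzero at one time, and hence at all times. We write $\Xi(P)$ for the set of active modes of $P$, and identify $P$ with its extension by zero to any larger system.

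Two periodic orbits $P,Q$ are \emph{linked} if, in the system with frequencies $\Xi(P)\cup\Xi(Q)$, both are hyperbolic and there are transverse connections from $P$ to $Q$ and from $Q$ to $P$. A \emph{ladder} is a finite sequence
\[
 P_0,\ P_1,\ \dots,\ P_{n_*}=\lambda P_0,\qquad\lambda>1,
\]
whose consecutive terms are linked.

Links persist under small changes of the frequencies, and the continuation of $P$ depends only on its active frequencies. The linearization at $P$ in an inactive mode $\xi$ is Hill's equation $y''+\xi^2c_P(t)y=0$. Thus every $\xi\in\Xi(Q)\setminus\Xi(P)$ lies in an open instability interval, or \emph{gap}, of this equation.

\subsection{Shear and weight}
Let $X=(q_\xi,p_\xi)$ be an active mode, and set $X^\perp=(-p_\xi,q_\xi)$. Any other solution of the same planar linear equation, with the same $c(t)$, can be written as $\alpha X+\ell X^\perp/|X|^2$. Differentiation gives
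\begin{equation}\label{shear}
 \ell'=0,\qquad \alpha'=\sh\,\ell,\qquad
 \sh:=\xi(1-c)\frac{q_\xi^2-p_\xi^2}{|X|^4}.
\end{equation}
Put also $\wt=\xi c\,q_\xi^2$. On a periodic orbit $P$ we define
\[
 R_\xi(P)=\oint\sh\,dt\Big/\oint\wt\,dt .
\]

\subsection{From planar maps to connections}
Consider a Poincar\'e map $(u,v,z)\mapsto(u_+,v_+,z_+)$ between local sections, where $\dim u=\dim v$ and $z\in\R^2$. We say that it \emph{realizes} a planar map $g$ with error $\eta$ if its graph has the form
\[
 (u,v_+,z_+)=G(u_+,v,z),\qquad \|G-(0,0,g(z))\|_{C^1}\le\eta,
\]
for $(u_+,v)$ in a fixed box around zero and $z$ in a fixed domain.

\begin{lemma}[Lifting]\label{lift}
Let $(g_n)_{n\in\Z}$ take finitely many values among smooth planar local diffeomorphisms. Let $z_{n+1}=g_n(z_n)$ stay in compact subsets of their domains, and assume that $(\zeta_n)\mapsto(\zeta_{n+1}-Dg_n(z_n)\zeta_n)$ is invertible on $\ell^\infty$. Suppose that each map is realized, between matching sections, with sufficiently small error $\eta$. Then a unique trajectory stays close to $(0,0,z_n)$, and its distance from this sequence is $O(\eta)$.

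If $(g_n,z_n)$ is periodic, the trajectory is a hyperbolic periodic orbit. If it is asymptotic at both ends to such periodic sequences, the trajectory is a transverse connection between the corresponding orbits.
\end{lemma}

\begin{proof}
Trajectories are the zeros of the map
\[
 (u_n,v_n,z_n)_n\longmapsto\bigl((u_n,v_{n+1},z_{n+1})-G_n(u_{n+1},v_n,z_n)\bigr)_n
\]
on $\ell^\infty$. It is $C^1$ close to a map with a nondegenerate zero, so it has a unique nearby zero, which is nondegenerate. Uniqueness gives periodicity in the first case. In the second it identifies all limits of shifted sequences, and so gives convergence at both ends. Nondegeneracy excludes bounded variational sequences, which means hyperbolicity and transversality respectively.
\end{proof}

\section{Moving one frequency}\label{sec:move}

\begin{proposition}[Replacement of a mode]\label{move}
Let $P,Q$ be linked, let $\xi$ be active on both, and assume $R_\xi(P)\ne R_\xi(Q)$. For all small $\delta>0$, a finite chain of links joins $P$ to its continuation $P^\delta$, in which $\xi$ is replaced by $\xi\sqrt{1+\delta}$. The threshold for $\delta$ is uniform under small changes of the frequencies.
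\end{proposition}

The limiting problem consists of the pendula
\begin{equation}\label{pend}
 \alpha'=RL,\qquad L'=-\sin\alpha\cos\alpha,
\end{equation}
with energy $RL^2+\sin^2\alpha$ and equilibria $O_0=(0,0)$, $O_1=(\pi/2,0)$. Fix two different values $R_1,R_2$ of the same sign. A \emph{program} is a bi-infinite sequence of positive-time maps of these two flows.

\begin{lemma}[Two pendula]\label{pendula}
There are periodic programs for which $O_0$ and $O_1$, respectively, are hyperbolic. In each direction there is a transverse connection between them, along a program that agrees with the periodic ones outside a finite interval.
\end{lemma}

\begin{proof}
The substitution $\alpha\mapsto\pi/2-\alpha$ exchanges the equilibria and changes the sign of $R$. We may therefore assume $R_1>R_2>0$. Then $O_1$ is a saddle, and for it we repeat the time-one map of the first flow. For $O_0$ we alternate the two flows for times $\pi/(2\sqrt{R_i})$. The multipliers of the product are $-(R_2/R_1)^{\pm1/2}$.

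Leave $O_1$ along a separatrix of the first flow. Switch to the second flow whenever $\alpha=0$, and to the first whenever $L=0$. The value of $\sin^2\alpha$ at successive turning points decreases by the factor $R_2/R_1$. We thus reach an arbitrarily small level curve around $O_0$. It meets the local stable curve of the periodic program, which gives a connection.

Choose a point of this connection near $O_0$ with $\alpha L\ne0$. The two level curves through it are transverse, so one of them is transverse to the transported unstable direction. A full turn along that curve fixes the point. Its derivative is a nontrivial shear, since the period of a pendulum has positive derivative with respect to the amplitude. Inserting this turn, if necessary, makes the connection transverse. The reversal $(t,L)\mapsto(-t,-L)$ preserves both periodic programs up to a shift, and gives the opposite connection.
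\end{proof}

\begin{proof}[Proof of Proposition~\ref{move}]
\emph{Slow variables.} Add the mode $\xi'=\xi\sqrt{1+\delta}$, and set $\mathbf q=(q_\xi,q_{\xi'}/\sqrt{1+\delta})$ and $\mathbf p=(p_\xi,p_{\xi'})$. Then
\[
 \mathbf q'=\xi\mathbf p,\qquad \mathbf p'=-\xi c\,\diag(1,1+\delta)\mathbf q .
\]
With $\mathsf R_\alpha$ the rotation by $\alpha$, write
\[
 \mathbf q=\mathsf R_\alpha\Bigl(q,\frac{-\ell p}{q^2+p^2}\Bigr),\qquad
 \mathbf p=\mathsf R_\alpha\Bigl(p,\frac{\ell q}{q^2+p^2}\Bigr).
\]
Let $w$ consist of the scalars $(q,p)$ and the other modes. These coordinates are regular for small $\ell$ and $w$ near the compact cycle formed by $P$, $Q$ and their connections, because mode $\xi$ does not vanish there.

We have $\ell=\det(\mathbf q,\mathbf p)$, so $\ell'=-\delta\xi c\,\mathbf q_1\mathbf q_2$. For $\delta=0$ the system is invariant under rotations and reflections of the plane. Hence $w'=V(w)+O(\ell^2)$, where $V$ is the original vector field, and $\alpha'=\sh\ell+O(\ell^3)$ by \eqref{shear}. Setting $\ell=\sqrt\delta L$, we obtain
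\begin{equation}\label{slow}
\begin{gathered}
 w'=V(w)+O(\delta),\\
 \alpha'=\sqrt\delta\,\sh(w)L+O(\delta),\qquad
 L'=-\sqrt\delta\,\wt(w)\sin\alpha\cos\alpha+O(\delta),
\end{gathered}
\end{equation}
with remainders in $C^1$ for bounded $z=(\alpha,L)$.

\emph{Passages.} Take a section through $P$ with coordinates $(u,v)$ that straighten its local invariant manifolds. Fix an odd number of times $t_i>0$. Consider the passage that stays alternately near $P,Q,\dots,P$ and switches along the given connections. Its $i$th stay lasts $\lfloor t_i/(\sqrt\delta\oint\wt)\rfloor$ periods. Inserting sections at bounded time intervals turns \eqref{slow} into $O(\delta^{-1/2})$ steps
\[
 w_{n+1}=F_n(w_n)+O(\delta),\qquad z_{n+1}=z_n+\sqrt\delta f_n(w_n,z_n)+O(\delta).
\]
The cycle is uniformly hyperbolic. Given the initial $v$, the final $u_+$ and any bounded sequence $(z_n)$, the first recursion therefore has a unique solution near the prescribed route. Its derivative with respect to $(z_n)\in\ell^\infty$ is $O(\delta)$, and its derivative with respect to $(u_+,v)$ decays exponentially away from the ends. It lies within $O(\delta)$ of $P$ or $Q$, apart from transients that decay exponentially away from the ends and the switches.

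Substitution in the second recursion gives a fixed point problem with Lipschitz constant $O(\delta)$. The transients contribute $O(\sqrt\delta)$ in $C^1$. What remains is the Euler scheme for \eqref{pend}, with $R$ alternately equal to $R_\xi(P)$ and $R_\xi(Q)$ for the times $t_i$. As $\delta\to0$, the passage thus realizes this composition of flows with error tending to zero. By rapid alternation, we can realize with arbitrarily small error any positive-time map of \eqref{pend} with $R$ between these two values. All estimates are locally uniform in the frequencies.

\emph{Conclusion.} Choose different $R_1,R_2$ of the same sign strictly between the two values. Lemmas~\ref{pendula} and~\ref{lift} give hyperbolic periodic orbits $U_0,U_1$ of the enlarged system, with transverse connections both ways. Each visits neighbourhoods of both $P$ and $Q$. By uniqueness and the reflection symmetries, $z\equiv O_0$ on $U_0$ and $z\equiv O_1$ on $U_1$. Thus $\xi'$ is the only inactive mode of $U_0$, and $\xi$ the only inactive mode of $U_1$.

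The maximal invariant set near a transverse heteroclinic cycle is a persistent transitive hyperbolic set, and any two of its periodic orbits are transversely connected \cite{KH}. The orbit $U_0$ belongs to this set, and $U_1$ to its continuation. Hence $P,U_0,U_1,P^\delta$ is the required chain.
\end{proof}

\section{Existence of a ladder}\label{sec:ladder}

\begin{proposition}\label{ladder}
For every sufficiently small $\eps>0$ there is a ladder.
\end{proposition}

We find a homoclinic loop of a simple mode. We do not decide whether its separatrices split; both possibilities lead to a ladder.

\subsection{The second harmonic}
Let $\Gamma$ be the periodic orbit with $\Xi(\Gamma)=\{1\}$. Add a frequency $\nu$ near $2$, and write
\[
 q_1-ip_1=\sqrt E\,e^{i\theta},\qquad q_\nu-ip_\nu=\eps\zeta ,
\]
with $\zeta$ in a fixed large disc. Since $\theta'=1+(c-1)\cos^2\theta$, we may use $\theta$ as time:
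\begin{equation}\label{zeta}
 \frac{d\zeta}{d\theta}=i\nu\,\frac{\zeta+(c-1)\Re\zeta}{1+(c-1)\cos^2\theta}.
\end{equation}
The energy constraint determines $E$ and gives
\begin{equation}\label{Ec}
\begin{aligned}
 E&=E_\Gamma(\theta)-\eps^2|\zeta|^2+O(\eps^3|\zeta|^2),\qquad E_\Gamma=\eps+O(\eps^2),\\
 c&=c_\Gamma(\theta)+a\eps^2\bigl((\Re\zeta)^2-|\zeta|^2\cos^2\theta\bigr)+O(\eps^3|\zeta|^2).
\end{aligned}
\end{equation}
Equation \eqref{zeta} is $\pi$-periodic in $\theta$. Its map $F$ over $[0,\pi]$ is analytic and area preserving, and is reversed by $\zeta\mapsto\pm\bar\zeta$. Two iterates make one full turn. Let $S(\zeta)$ and $W(\zeta)$ be the integrals of $\sh\,dt$ and $\wt\,dt$, for mode $1$, over the half turn starting at $\zeta$.

\begin{lemma}\label{harm}
One can choose $\nu=2+O(\eps)$ so that, with all derivatives,
\begin{equation}\label{F}
 F(\zeta)=\zeta+\frac{\pi i}2\eps^2\bigl(\kappa\bar\zeta+a|\zeta|^2\zeta\bigr)+O(\eps^3).
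\end{equation}
Moreover $S(0)=-\pi a/4+O(\eps)$, $W(0)=\pi\eps/2+O(\eps^2)$, and
\begin{equation}\label{SW}
 S(\zeta)-S(0)=O(\eps^2|\zeta|^2),\qquad
 W(\zeta)-W(0)=-\frac\pi2\eps^2|\zeta|^2+O(\eps^3|\zeta|^2).
\end{equation}
\end{lemma}

\begin{proof}
On $\Gamma$ put $d\tau=\sqrt c\,dt$ and $\sigma=q_1^2$. Then $\sigma_\tau^2=4\sigma(\eps-\int_0^\sigma m_*)/m_*(\sigma)$, and so
\[
 \sigma_{\tau\tau}=2\eps-4\sigma+3a\sigma^2-4a\eps\sigma+O(\eps^3).
\]
The solution is even and has period $\pi/\omega$, with $\omega=1+O(\eps)$. Its leading term is $\eps\cos^2\omega\tau$, and the coefficient of $\cos4\omega\tau$ is $-a\eps^2/32+O(\eps^3)$. Since $\log c=a\sigma+(b-a^2/2)\sigma^2+O(\eps^3)$, the corresponding coefficient of $\log c$ is $\kappa\eps^2+O(\eps^3)$. Higher harmonics are $O(\eps^3)$.

In the linearized equation, $y=e^{-2i\omega\tau}(c^{1/4}q_\nu-ic^{-1/4}p_\nu)$ satisfies
\[
 y_\tau=i(\nu-2\omega)y+\tfrac14(\log c)_\tau e^{-4i\omega\tau}\bar y .
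\]
Over one period the second harmonic contributes $\frac{\pi i}2\kappa\eps^2\bar y$. The first harmonic contributes nothing at first order, and an imaginary multiple of $\eps^2y$ at second order. We cancel the latter by choosing $\nu-2\omega=O(\eps^2)$. This gives the linear part of \eqref{F}.

By \eqref{Ec}, the leading nonlinear term in \eqref{zeta} is
\begin{equation}\label{cubic}
 i\nu a\eps^2\bigl((\Re\zeta)^2-|\zeta|^2\cos^2\theta\bigr)\bigl(\Re\zeta-\zeta\cos^2\theta\bigr).
\end{equation}
Insert $\zeta=\zeta_0e^{2i\theta}$, multiply by $e^{-2i\theta}$, and integrate over $[0,\pi]$. The result is $\frac{\pi i}2a\eps^2|\zeta_0|^2\zeta_0+O(\eps^3)$.

Finally $\wt=cE\cos^2\theta$, and
\[
 \sh=-\frac{m_*(|q|^2)-1}{|q|^2}\Bigl(\cos^2\theta+\frac{\eps^2(\Re\zeta)^2}E\Bigr)\cos2\theta .
\]
The remaining assertions follow from \eqref{Ec} and $\int_0^\pi(\Re\zeta)^2\cos2\theta\,d\theta=O(\eps|\zeta|^2)$.
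\end{proof}

In particular,
\begin{equation}\label{sign}
 S(\zeta)-R_1(\Gamma)W(\zeta)=-\frac{\pi a}4\eps|\zeta|^2\bigl(1+O(\eps)\bigr).
\end{equation}
Every periodic orbit $Q\ne\Gamma$ in the disc therefore has $R_1(Q)\ne R_1(\Gamma)$.

The flow $\zeta'=\frac{\pi i}2(\kappa\bar\zeta+a|\zeta|^2\zeta)$ has a saddle at zero and a homoclinic loop $\gamma_0(s)$ on the lemniscate $2\kappa\Re\zeta^2+a|\zeta|^4=0$. The loop crosses a coordinate axis transversely at $s=0$. As $\eps\to0$, the iterate $F^{\lfloor\eps^{-2}\rfloor}$ converges smoothly to the time-one map. Hence $F$ has a saddle, with multipliers $\Lambda^{\pm1}$, $\Lambda>1$, and an unstable branch crossing that axis. By reversibility the crossing point is homoclinic, and the stable branch is the mirror image of the unstable one. By analyticity, either the branches coincide, or they meet there with finite odd order.

\subsection{Split separatrices}
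In the second case there is a transverse homoclinic orbit nearby. This is classical \cite{CR}; we recall the reason. Use Moser's coordinates \cite{Mos}, in which $F(u,v)=(\Lambda(uv)u,v/\Lambda(uv))$. Near a homoclinic point $(u_0,0)$, the $u$-component of the map along the loop is $A(u)+vD(u,v)$. Here $A$ has a zero of odd order $n$ at $u_0$.

Suppose $n\ge3$. Then $D(u_0,0)\ne0$, because the map is invertible. After the loop and $l$ further iterates, the unstable curve contains a graph $v=g_l(u)$ over a neighbourhood of $u_0$, with $|g_l|\asymp\Lambda^{-l}$ and $|g_l'|\le C\Lambda^{-l}$. The function $A+g_lD$ has a zero at distance $\asymp\Lambda^{-l/n}$ from $u_0$. There $|A'|\gg\Lambda^{-l}$, so the zero is simple for large $l$.

The Smale--Birkhoff theorem now gives a periodic orbit $Q\ne\Gamma$ in the disc that is linked to $\Gamma$. By \eqref{sign} and Proposition~\ref{move}, a chain of links joins $\Gamma$ to $\sqrt{1+\delta}\,\Gamma$. This is a ladder.

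\subsection{Coinciding separatrices}\label{sec:double}
Suppose now that the branches coincide. Using the logarithm of the linearizing coordinate on the unstable curve, parametrize the loop analytically so that $F(\gamma(\phi))=\gamma(\phi+1)$ and $\gamma(0)$ is on the axis. Then $\gamma(s/\eps^2)\to\gamma_0(s)$ in $C^1$, with uniform exponential bounds on both tails.

We add a third frequency $\xi$. Let $A(\zeta)$ be the matrix of $y''+\xi^2cy=0$ over the half turn starting at $\zeta$, and put $A_0=A(0)$. When $\xi$ is inside a stability band of $\Gamma$, define
\begin{equation}\label{B}
 B(\phi)=\lim_{n\to\infty}A_0^{-n}A(\gamma(\phi+n-1))\cdots A(\gamma(\phi-n))A_0^{-n}.
\end{equation}
This matrix is analytic in $(\phi,\xi)$, and $B(\phi+1)=A_0B(\phi)A_0^{-1}$.

A diagonal rescaling gives a complex coordinate $z$ for the new mode, in which $A_0$ is a rotation and time reversal is $z\mapsto\bar z$. On the invariant plane $\zeta=0$, the nonlinear half-turn map is odd. If the rotation is irrational, it has the normal form
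\begin{equation}\label{twist}
 z\longmapsto e^{i\chi|z|^2}A_0z+O(|z|^5),\qquad \chi\in\R.
\end{equation}
Finally set $M(\phi,z)=\det(B(\phi)z,\partial_\phi B(\phi)z)$.

\begin{lemma}\label{scatter}
For small $\eps$ there are a frequency $\xi$, with $A_0$ an irrational rotation and $\chi\ne0$, and a point $(\phi_0,z_0)$, $|z_0|=1$, with the following properties.
\begin{itemize}
\item[\textup{(a)}] $M=0$ and $\partial_\phi M\ne0$ at $(\phi_0,z_0)$. Thus $M=0$ defines $\phi(z)$ near $z_0$.
\item[\textup{(b)}] The map $\mathcal S(z)=B(\phi(z))z$ satisfies $\partial_\theta|\mathcal S(e^{i\theta}z_0)|\ne0$ at $\theta=0$.
\item[\textup{(c)}] $\langle B(\phi_0)z_0,B(\phi_0)(iz_0)\rangle\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: an explicit range of frequencies.} Take $\xi^2=1-a\eta\eps^3$, with $\eta>0$ small and independent of $\eps$. Write $(y,y')=\alpha X+\eps^2LX^\perp/|X|^2$, where $X=(q_1,p_1)$. As in \eqref{slow},
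\[
 \alpha'=\eps^2\sh L+O(\eps^3),\qquad L'=a\eta\eps\,\wt\,\alpha+O(\eps^3).
\]
The remainders are linear in $(\alpha,L)$, with coefficients that differ from their values on $\Gamma$ by $O(\eps^4|\zeta|^2)$. In these coordinates Lemma~\ref{harm} gives
\begin{gather*}
 A_0=I+\eps^2\Omega+O(\eps^3),\qquad A(\zeta)-A_0=\eps^3|\zeta|^2\bigl(\Pi+O(\eps)\bigr),\\
 \Omega=\frac{\pi a}4\begin{pmatrix}0&-1\\2\eta&0\end{pmatrix},\qquad
 \Pi=-\frac{\pi a\eta}2\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\end{gather*}
The change of frame only conjugates $B$ by a constant matrix. Passing from Riemann sums to integrals in \eqref{B}, we get, uniformly for $\phi\in[0,1]$,
\[
 \frac{B-I}\eps\to\int_\R|\gamma_0|^2e^{-s\Omega}\Pi e^{s\Omega}ds,\qquad
 \frac{\partial_\phi B}{\eps^3}\to\int_\R(|\gamma_0|^2)'e^{-s\Omega}\Pi e^{s\Omega}ds .
\]
Identify $\Omega$ with multiplication by $i\omega_0$, where $|\omega_0|\asymp\sqrt\eta$. The antilinear part $\pi_1\bar z$ of the nilpotent map $\Pi$ is nonzero. Hence $\beta_0=\pi_1\int|\gamma_0|^2e^{-2i\omega_0s}ds\ne0$ for small $\eta$, and on $|z|=1$
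\[
 M=2\omega_0\eps^3\Re(\beta_0\bar z^2)+o(\eps^3),\qquad
 \langle Bz,B(iz)\rangle=2\eps\Im(\beta_0\bar z^2)+o(\eps).
\]
Fix $\eps$ small. There is then an open interval of frequencies with the following properties for all $\phi$: the matrix $B$ is close to $I$ and is not a rotation, the quadratic form $M$ is indefinite, and (c) holds on its null directions.

This interval lies in the first or second band of $\Gamma$. The first two gaps are open, by $S(0)\ne0$ and \eqref{F}. The band therefore has simple edges, in the sense that $\partial\tr A_0/\partial(\xi^2)\ne0$ there \cite{Ea}. The coefficient $\chi$ is analytic on the band. Averaging \eqref{cubic} over the initial phase gives $\chi=\pi a\xi/4+O(\eps)$ at $\xi=1/2$ and $\xi=3/2$. Its zeros are thus isolated.

\emph{Step 2: the antilinear part of $B$ has nonconstant modulus.} Return to the coordinates $(y,y')$. Parametrize the closed band by $\vartheta\in[0,\pi]$, with $\tr A_0=2\cos\vartheta$. Since the edges are simple, $\xi^2$ is holomorphic in $\vartheta$ near $[0,\pi]$. So is $B$, because the exponential decay of $\gamma$ dominates the growth of $A_0^{\pm n}$ there.

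Choose a real vector $v_0$ that is not an eigenvector of $A_0$ at either edge. Put
\[
 v=(A_0-e^{-i\vartheta})v_0,\qquad \beta(\phi,\vartheta)=\det(v,B(\phi)v).
\]
Then $A_0v=e^{i\vartheta}v$, and $\beta(\phi+1,\vartheta)=e^{-2i\vartheta}\beta(\phi,\vartheta)$. Inside the band, $|\beta|$ is the modulus of the antilinear part of $B$, times a positive factor independent of $\phi$. By Step~1, $\beta(0,\cdot)\not\equiv0$.

Suppose that $|\beta|$ is independent of $\phi$ for a set of $\vartheta$ accumulating in $(0,\pi)$, and hence for all $\vartheta\in[0,\pi]$. The meromorphic function $g=\beta(\phi,\cdot)/\beta(0,\cdot)$ then has modulus one on $[0,\pi]$. It has no poles there, and Cauchy's formula shows that it is continuous in $(\phi,\vartheta)$. It is real on the vertical lines through $0$ and $\pi$, where $\xi^2$ and $v$ are real. Thus $g(\phi,0)=g(\phi,\pi)=1$ for all $\phi$. The increment of $\arg g$ over $0\le\phi\le1$ is continuous in $\vartheta$ and congruent to $-2\vartheta$ modulo $2\pi$. It cannot vanish at both $0$ and $\pi$, a contradiction.

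We can therefore fix $\xi$ in the interval of Step~1 so that $|\beta|$ is nonconstant in $\phi$, $\chi\ne0$, and the rotation is irrational.

\emph{Step 3: choice of the point.} Let $\Psi(\phi,\theta)$ be the principal argument of $e^{-i\theta}B(\phi)e^{i\theta}$. Then
\[
 \partial_\phi\Psi=M\,|Be^{i\theta}|^{-2},\qquad \partial_\theta\Psi=|Be^{i\theta}|^{-2}-1 .
\]
Let $\theta(\phi)$ be either of the two analytic null directions of $M$. By the conjugacy rule for $B$, we have $\theta(1)\ne\theta(0)$, while $\Psi(\phi,\theta(\phi))$ is $1$-periodic. The derivative of the latter is $(\varrho^{-2}-1)\theta'$, where $\varrho(\phi)=|B(\phi)e^{i\theta(\phi)}|$. If $\varrho$ is constant, it follows that $\varrho=1$, and that $\Psi(\phi,\theta(\phi))$ is a constant critical value of $\Psi(\phi,\cdot)$.

Write $Bz=b_1z+b_2\bar z$, with $|b_1|^2-|b_2|^2=1$. The function $\Psi(\phi,\cdot)$ has exactly two critical points modulo $\pi$, and its critical values differ by $2\arcsin|b_2/b_1|$. By Step~2, $\varrho$ is therefore nonconstant for one of the null directions. Choose $\phi_0$ with $\varrho'\theta'\ne0$, and set $z_0=e^{i\theta(\phi_0)}$. Then $\partial_\phi M=-\theta'\partial_\theta M\ne0$, and the derivative in (b) is $\varrho'/\theta'$.
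\end{proof}

\paragraph{Two linked orbits.}
We use the following standard local description of the four-dimensional half-turn map \cite{SSTC,GT17}. There are coordinates $(u,v,z)$, of any prescribed finite smoothness and compatible with $z\mapsto-z$, in which the centre-stable and centre-unstable manifolds are $u=0$ and $v=0$, with strong fibres $z=\text{const}$. Let $F_0$ be the map \eqref{twist}. For orbit segments of length $n$ near the origin, $(u_0,v_n,z_n-F_0^n(z_0))$ is a function of $(v_0,u_n,z_0)$, and is exponentially small in $n$ in the $C^1$ norm.

At the entrance of the loop use $\phi$ in place of $u$. Up to fixed rotations, which we absorb in $z$, the map along the loop has the form
\[
 z_+=B(\phi)z+O(|z|^3+|v||z|),\qquad u_+=\mathcal Q(\phi,z)+O(|z|^4+|v|),
\]
with $\mathcal Q$ quadratic in $z$. On each of $\{v=0\}$ and $\{u=0\}$, the symplectic form is the pullback of the area form in $z$. Apply its invariance to the vectors $\partial_\phi$ and $\delta z$ at $v=0$. To first order in $z$, this says that $\partial_z\mathcal Q\cdot\delta z$ is a nonzero multiple of $\det(B\,\delta z,\partial_\phi B\,z)$. Thus $\mathcal Q$ is $M$ times a nonvanishing function of $\phi$.

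Rescale $z$ by $\sqrt J$ and the incoming $v$ by $J^2$. Follow the loop, and then stay near the origin for $n$ iterates. Given $K>0$ and an angle $\psi$, irrationality allows us to choose $n=n(J)$ so that, as $J\to0$, we have $nJ\to K$ and the total linear rotation tends to $\psi$. We also take the total number of iterates even. The matching condition for $u$ becomes $M(\phi,z)=o(1)$ in $C^1$. By (a), with $\phi-\phi(z)$ as unstable coordinate, this passage realizes
\[
 \mathcal T\circ\mathcal S,\qquad \mathcal T(z)=e^{i(\psi+K\chi|z|^2)}z,
\]
with error tending to zero. By reversibility, the same holds with $\mathcal S$ replaced by $\widetilde{\mathcal S}(z)=\overline{\mathcal S^{-1}(\bar z)}$.

Put $z_1=\mathcal S(z_0)$. For each $K$, choose the angles in two twists, with parameters $K$ and $2K$, so as to close the cycle
\[
 z_0\xrightarrow{\ \mathcal S\ }z_1\longrightarrow\bar z_1\xrightarrow{\ \widetilde{\mathcal S}\ }\bar z_0\longrightarrow z_0 .
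\]
Both $\mathcal S$ and $\widetilde{\mathcal S}$ preserve area, because $M=0$ and $\phi(z)$ is homogeneous of degree zero. By (b), both send the angular direction to a direction with nonzero radial component. For large $K$, each passage therefore expands a fixed narrow cone around the angular direction and maps it into itself. Every concatenation of the cycles for $K$ and $4K$ is thus hyperbolic. For small $J$, Lemma~\ref{lift} gives linked periodic orbits $Q_K,Q_{4K}$, with all three modes active.

\paragraph{The three ratios.}
We show that $Q_K$ and $Q_{4K}$ have different ratios for every mode. Below $J\to0$, and the constants $c_i$ do not depend on $K$.

For mode $1$, sum $\int(\sh-R_1(\Gamma)\wt)\,dt$ over the half turns. By \eqref{sign}, the two excursions contribute a limit $c_0\ne0$. The rest is, to leading order, a sum of values of a quadratic form in $z$, and tends to $c_1K$. Hence
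\[
 \frac{R_1(Q_K)-R_1(\Gamma)}J\longrightarrow\frac{c_0+c_1K}{3KW(0)} .
\]

For mode $\xi$, we have $\oint\wt\to c_2K$ with $c_2>0$. By \eqref{shear}, $\oint\sh$ is, up to the choice of orientation, the sum of the quantities
\[
 \frac{\langle\mathcal Az,\mathcal A(iz)\rangle}{|z|^2|\mathcal Az|^2},
\]
where $\mathcal A=A(\zeta)+O(|z|^2)$ is the half-turn matrix of the planar equation. This expression is additive under composition and vanishes for rotations. It changes sign both under inversion and under conjugation by a reflection. The two excursions therefore have equal leading contributions, and by (c) their sum is $(c_3+o(1))/J$ with $c_3\ne0$. The term $O(|z|^2)$ contributes, at each step and to leading order, a continuous function of $\arg z$. By equidistribution,
\[
 JR_\xi(Q_K)\longrightarrow\frac{c_3+c_4K}{c_2K}.
\]

For mode $\nu$, $\oint\wt$ stays between positive constants. The monodromy of its planar equation, based in an excursion, has norm $\asymp1+|\oint\sh|$. It is a product of bounded factors and two blocks of norms $\Lambda^{(K+o(1))/J}$ and $\Lambda^{(2K+o(1))/J}$, all of determinant one. The limit points of $J\log_\Lambda|R_\nu(Q_K)|$ therefore lie in $[K,3K]$. For $Q_{4K}$ they lie in $[4K,12K]$.

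Fix $J$ small, and apply Proposition~\ref{move} to the three modes in succession, with the same $\delta$. We obtain a chain from $Q_K$ to $\sqrt{1+\delta}\,Q_K$. This completes the proof of Proposition~\ref{ladder}.\qed

\section{Walking up and down the ladder}\label{sec:itin}

\subsection{The reference curve}
Fix $\eps$ and a ladder. Extend it by $P_{n+n_*}=\lambda P_n$, and put $N_n=\lambda^{n/n_*}$. We use the elements $j$ of $\bigcup_n\Xi(P_n)$ as labels. They form finitely many geometric progressions. If $j\in\Xi(P_n)$, then $j\asymp N_n$. Hence the indices $n$ at which a given label occurs differ by at most a constant $D_0$.

Mode $j$ will receive a slightly perturbed frequency $\xi_j$, with $|\xi_j/j-1|\le\eta$. Fix $\eta$ so small that all orbits and links persist, with constants that are uniform after rescaling. We also require the intervals
\[
 I_j=[(1-2\eta)j,(1+2\eta)j]
\]
to be disjoint, and $I_j$ to remain in a gap of each orbit at which $j$ is an inactive mode of a link. We keep the notation $P_n$ for the continued orbits, and mark a point on each.

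Fix an integer $D>D_0$ with the following property: if $j\in\Xi(P_n)$ and $n<k-D$, then the planar equation of frequency $\xi_j$ along $P_k$ has a uniformly bounded propagator. This holds for large $D$. Indeed its monodromy is
\[
 I+\xi_jT_k\left[\begin{pmatrix}0&1\\-\langle c\rangle&0\end{pmatrix}+O(\xi_jT_k)\right],
\]
where $T_k\asymp1/N_k$ is the period and $\langle c\rangle$ is the mean of $c$. Having determinant one, it preserves a uniformly positive definite quadratic form.

For $k\ge k_0$, \emph{stage $k$} consists of $\lceil k^{1/2}\rceil$ round trips
\[
 P_k\to P_{k-1}\to\dots\to P_{k-D}\to\dots\to P_{k-1}\to P_k,
\]
followed by the step $P_k\to P_{k+1}$. Each arrow is a \emph{block}, and \emph{uses} the modes of its link.

On a block we follow the corresponding connection over a time interval $[-\tau_-/N_k,\tau_+/N_k]$ around a fixed central point. We take
\[
 \tau_\pm=\begin{cases}k^{4/5}+O(1)&\text{if the orbit at that end is }P_k,\\
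 k^{1/10}+O(1)&\text{otherwise.}\end{cases}
\]
The bounded corrections place the limiting periodic solution at its marked point. Within time $1/N_k$ of each end, we interpolate smoothly to that periodic solution.

Concatenation gives a smooth curve $Y(s)=(q_Y,p_Y)$, $0\le s<s_\infty$. Stage $k$ lasts $\asymp k^{13/10}/N_k$, so $s_\infty$ is finite and tends to zero as $k_0\to\infty$. Let $V$ be the vector field \eqref{sys}, and put $c_Y=m_*(|q_Y|^2)$. For a small fixed $\mu>0$,
\begin{equation}\label{defect}
 |Y'-V(Y)|\le CN_k\rho_k^2\quad\text{in stage }k,\qquad \rho_k:=\exp(-\mu k^{1/10}).
\end{equation}

From now on the constants do not depend on $k_0$, which is taken large. When no index is shown, $N$ and $\rho$ refer to the current stage. Labels that are never used are discarded.

Let $k(j)$ be the first stage that uses $j$. The \emph{life} $[s_j^-,s_j^+]$ of $j$ is the union of the stages $i\ge k_0$ with
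\[
 k(j)^{-2}\le N_i/N_{k(j)}\le k(j)^2 .
\]
It contains all uses of $j$. With $k=k(j)$, it has $O(\log k)$ stages and length at most $k^C/\xi_j$, and $\rho\asymp\rho_k$ on it. A \emph{rest interval} of $j$ is a maximal union of consecutive blocks in its life that do not use $j$.

\subsection{Choice of the frequencies}
During a rest interval, mode $j$ may meet many stable and unstable regimes. We control them all at once by a boundary value problem for
\begin{equation}\label{rest}
 (q,p)'=\xi_j(p,-c_Yq)+f .
\end{equation}
At an endpoint shared with a block that uses $j$, the frequency $\xi_j$ lies in a gap of the current periodic orbit. There we prescribe the stable Floquet component at a left endpoint, and the unstable one at a right endpoint. At any other endpoint we prescribe $q$.

We also consider the intervals $[s_j^-,s_j^-+i/j]$, $i=1,2,\dots$, that precede the first use of $j$. On these we prescribe $q$ at both ends.

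\begin{lemma}[Nonresonance]\label{wegner}
The frequencies can be chosen so that all these problems are uniquely solvable, with
\[
 \sup|(q,p)|\le k(j)^C\bigl(|\text{\rm boundary data}|+\xi_j^{-1}\sup|f|\bigr).
\]
\end{lemma}

\begin{proof}
Choose the $\xi_j/j$ independently and uniformly in $[1-\eta,1+\eta]$. Fix $j$ and one of its intervals, put $k=k(j)$, and rescale time so that $j=1$. On this interval $c_Y$ is, up to translation, independent of $\xi_j$.

Beyond each endpoint with a Floquet condition, extend $c_Y$ to a half-line by the periodic coefficient. At the other endpoints impose the Dirichlet condition. This defines a self-adjoint operator $-c_Y^{-1}d^2/ds^2$ on $L^2(c_Y\,ds)$.

The window $\{\xi^2:\xi\in I_j\}$ does not meet the essential spectrum, and contains at most $k^C$ eigenvalues. To see this, insert Dirichlet conditions at the endpoints, which changes the count by at most two. The finite interval has length at most $k^C$, and a periodic half-line has at most one Dirichlet eigenvalue in each gap \cite{Ea}.

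Conditionally on the other frequencies, the probability that $\xi_j^2$ is within $k^{-C'}$ of the spectrum is therefore at most $Ck^{C-C'}$. There are at most $k^C$ intervals for each $j$, and boundedly many $j$ for each $k$. For large $C'$ the sum of all these probabilities is less than one.

Outside the exceptional events, every resolvent is bounded by a power of $k$, on $L^2$ and hence from $H^{-1}$ to $H^1$. With zero boundary data, \eqref{rest} is equivalent to
\[
 q''+\xi_j^2c_Yq=\xi_jf_2+f_1',
\]
with $f$ extended by zero and $q$ decaying on the added half-lines. The estimate follows from the Sobolev inequality and the equation. General boundary data are removed by subtracting a cutoff function.
\end{proof}

We fix such frequencies.

\section{Shadowing with a prescribed remainder}\label{sec:shadow}

We look for modes $X=Y+Z$, each defined on its life, and for a time change $dt=(1+h)\,ds$. Everything that is quadratically small in the elastic variable is represented, for now, by a given function $r$. Let $\mathcal K$ be the set of $r\in C^{1,1}_{\rm loc}([0,s_\infty))$ with
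\[
 |r|\le\rho^{3/2},\qquad |r'|\le N,\qquad |r''|\le N^2 .
\]
It is convex, and compact for locally uniform convergence. For $r\in\mathcal K$ we solve
\begin{equation}\label{shadow}
\begin{gathered}
 X_j'=(1+h)\,\xi_j(p_j,-cq_j),\qquad \langle Z,V(Y)\rangle=0,\\
 c=m_*\bigl(|q_Y|^2+2\langle q_Y,q_Z\rangle+r\bigr).
\end{gathered}
\end{equation}
The modes of the first block have zero stable component of $Z$ at $s=0$. At every other endpoint of a life we require $q_j=0$.

\begin{lemma}[The linear problem]\label{linear}
With these boundary conditions, the problem
\begin{equation}\label{lin}
 Z'=DV(Y)Z+hV(Y)+f,\qquad\langle Z,V(Y)\rangle=0,
\end{equation}
has a linear solution operator with the following property. If $1\le\theta\le2$ and $|f_j|\le\xi_j\rho^\theta$ for all $j$, then $|Z|+|h|\le k^C\rho_k^\theta$ in stage $k$.
\end{lemma}

\begin{proof}
\emph{One block.} Consider only the modes it uses, and rescale time so that $N_k=1$. Differentiating the constraint determines $h$. Split $Z$ into $e=\langle\nabla H(Y),Z\rangle$ and its component $z$ orthogonal to $V(Y)$ and $\nabla H(Y)$. By \eqref{defect},
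\[
 e'=O(|f|+\rho^2|Z|),\qquad z'=\mathcal A(s)z+O(|e|+|f|+\rho^2|Z|),
\]
where $\mathcal A$ is the normal linearization along the exact connection. By transversality, $\mathcal A$ has an exponential dichotomy on $\R$ \cite{Pa}. Its projections converge exponentially to the Floquet projections at both ends.

Prescribe $e$ at the right end. Prescribe also two \emph{inputs}: the stable component of $z$ at the left end and its unstable component at the right end. Let $\iota$ be their size. Call the complementary components the \emph{outputs}. The block has length at most $k$. Decreasing $\mu$ if necessary, we get a unique solution, with
\begin{equation}\label{block}
\begin{aligned}
 \sup(|Z|+|h|)&\le C(\iota+|e_{\rm right}|+k\sup|f|),\\
 |\text{outputs}|&\le C(\rho\,\iota+|e_{\rm right}|+k\sup|f|),\\
 |e_{\rm left}-e_{\rm right}|&\le C(\rho\,\iota+\rho|e_{\rm right}|+k\sup|f|).
\end{aligned}
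\end{equation}

\emph{Matching.} At a junction, the Floquet splitting is the direct sum of the splitting for the active modes and those for the separate inactive modes. The variable $e$ involves only the active modes. Continuity of $Z$ therefore means that $e$ is continuous and that each input comes from the adjacent block or rest interval. By Lemma~\ref{wegner}, the values coming from a rest interval are bounded by $k^C$ times its normalized forcing and the outputs of the blocks at its ends. We determine $e$ by summing its increments backward from $e=0$ at $s_\infty$.

This is a linear system for the outputs $o$ and the junction values $e$:
\[
 o=\mathcal M_1o+\mathcal M_2e+f^o,\qquad e=\mathcal M_3o+\mathcal M_4e+f^e .
\]
Use the supremum norm with weight $k^{C_1}\rho_k^\theta$. Since $\sum_{i\ge k}i^C\rho_i^\theta\le k^{C+1}\rho_k^\theta$, the terms $f^o,f^e$ are bounded for a suitable $C_1$. By \eqref{block}, $\mathcal M_2$ is bounded, while the other three operators have norm $O(\sup_{k\ge k_0}k^C\rho_k)$. The Neumann series converges, and \eqref{block} and Lemma~\ref{wegner} give the estimate.
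\end{proof}

Equation \eqref{shadow} has the form \eqref{lin}. On the set $|Z|,|h|\le\rho$, its forcing satisfies $|f_j|\le C\xi_j(\rho^2+|r|)$. Its Lipschitz constants are $C\xi_j\rho$ with respect to $(Z,h)$ and $C\xi_j$ with respect to $r$. Lemma~\ref{linear} and the contraction principle give a solution with
\begin{equation}\label{small}
 |Z|,\ |h|\le\rho .
\end{equation}
It depends continuously on $r\in\mathcal K$, because convergence in $\mathcal K$ implies convergence with weight $\rho^{5/4}$.

Differentiating the constraint expresses $h$ as a smooth function of $Y$, $Y'$, $r$ and the components of $Z$ used by the current block. Hence $h$ and $c$ are $C^{1,1}$, and those components of $Z$ are $C^{2,1}$. In each case the derivatives of order $i$ are $O(N^i)$.

The next lemma is the purpose of the round trips. Each mode is amplified by more than any power of its frequency, yet it never loses a power.

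\begin{lemma}[Large gain and no deep fall]\label{nofall}
Let $k=k(j)$. Then $X_j\ne0$, and
\begin{equation}\label{fall}
 |X_j(s)|\ge\exp(-Ck^{4/5})\,|X_j(s')|\qquad(s_j^-\le s'\le s\le s_j^+).
\end{equation}
If $k>k_0$, then also
\begin{equation}\label{gain}
 |X_j(s_j^-)|\le\exp(-k^{6/5}).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Before the first use.} Here $X_j$ solves \eqref{rest} with $|f|\le C\xi_j\rho|X_j|$ and $q_j(s_j^-)=0$. Apply Lemma~\ref{wegner} up to the last point $s_j^-+i/j$ preceding $s$, and absorb the forcing. This gives
\begin{equation}\label{mono}
 \sup_{[s_j^-,s]}|X_j|\le k^C|X_j(s)| .
\end{equation}

\emph{From the first use on.} We have $|X_j|\le C$ always. At the centre of each block that uses $j$, we have $|X_j|\ge1/C$ by \eqref{small}. The propagator has determinant one. It therefore suffices to bound it by $\exp(Ck^{4/5})$, starting from the latest such centre or from the beginning of the first such block.

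Let $n$ be the largest index with $j\in\Xi(P_n)$. Since $D>D_0$, after its first use the mode is used in every round trip up to the end of stage $n+D$. Until then, the time since its latest use is $O(k^{4/5}/\xi_j)$, and Gronwall's inequality gives the bound.

In each of the $O(\log k)$ remaining stages of its life there are $O(k^{1/2})$ long half-blocks. Each contributes a bounded factor, by the choice of $D$. Indeed, the coefficient there differs from the periodic one by an exponential tail and by $O(\rho)$. The rest of the stage lasts $O(k^{3/5}/\xi_j)$. These stages contribute $\exp(Ck^{3/5}\log k)$ in all. Together with \eqref{mono}, this proves \eqref{fall}.

\emph{The gain.} If $k>k_0$, mode $j$ is first used in the last block of stage $k$, and $\xi_j$ lies in a gap of $P_k$. Between two consecutive round trips there is an interval $[s_1,s_2]$ of length $k^{4/5}/N_k$ on which its equation is an $O(\rho)$ perturbation of the periodic one. By persistence of the exponential dichotomy, at the midpoint
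\[
 |X_j|\le Ce^{-k^{4/5}/C}\bigl(|X_j(s_1)|+|X_j(s_2)|\bigr).
\]
Using \eqref{mono} twice, we get $\sup_{[s_j^-,s_1]}|X_j|\le k^Ce^{-k^{4/5}/C}|X_j(s_2)|$. There are at least $k^{1/2}-1$ such intervals, so $|X_j(s_j^-)|\le\exp(-k^{13/10}/C)$.
\end{proof}

\section{From modes to compactly supported waves}\label{sec:waves}

Fix $r\in\mathcal K$, and pass to the time $t\in[0,T)$, where $T=\int_0^{s_\infty}(1+h)\,ds$. In stage $k$,
\begin{equation}\label{remaining}
 1/N_k\le T-t\le k^2/N_k .
\end{equation}
We build a compactly supported solution of the linear equation
\begin{equation}\label{wave}
 u_{tt}=c(t)\Delta u,
\end{equation}
and then choose $r$ so that $c=m(\|\nabla u\|^2)$. Norms without a subscript are in $L^2$.

\subsection{Three propagator estimates}
Let $\Phi_\xi(t,t')$ be the propagator of $(q,p)_t=\xi(p,-cq)$. Since $c$ is bounded, it is defined up to time $T$. We write $t_j^\pm$ for the endpoints of the life of $j$.

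First, for all $t,t'\in[0,T]$,
\begin{equation}\label{crude}
 |\Phi_\xi(t,t')|\le\exp\bigl(C\log^3(2+\xi)\bigr).
\end{equation}
Indeed, the stages with $N_k\le\xi^2$ have $k\le C\log(2+\xi)$. The total variation of $c$ on them is $O(\log^3(2+\xi))$, and the usual energy estimate applies. On the later stages $\xi(T-t)\le C$.

Second,
\begin{equation}\label{outside}
 |\Phi_\xi(t,t')|\le C\quad\text{if }\xi\asymp\xi_j\text{ and either }t,t'\le t_j^-\text{ or }t,t'\ge t_j^+ .
\end{equation}
After the life this follows from $\xi(T-t)\le C$. Before it, use the corrected energy
\[
 \mathcal E=c^{-1/2}p^2+c^{1/2}q^2+\frac{c_t}{2\xi c^{3/2}}\,qp,\qquad
 \mathcal E_t=\Bigl(\frac{c_t}{2c^{3/2}}\Bigr)_t\frac{qp}\xi .
\]
On the stages $i$ in question, $N_i\le C\xi/k(j)^2$. Hence $\mathcal E\asymp q^2+p^2$, and $\log\mathcal E$ varies by at most $C\sum_ii^{13/10}N_i/\xi\le C$.

Third, during the life of $j$, and for $|\xi-\xi_j|\le\xi_j^{1/2}$,
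\begin{equation}\label{coherent}
 \Bigl|\Phi_\xi(t,t_j^-)\Bigl(\tfrac\xi{\xi_j}q_j(t_j^-),\,p_j(t_j^-)\Bigr)-X_j(t)\Bigr|\le\xi_j^{-1/3}|X_j(t)| .
\end{equation}
To prove this, put $k=k(j)$ and represent all solutions of frequency $\xi_j$ by \eqref{shear}. Since $|\sh|\le C\xi_j/|X_j|^2$ and the life has length at most $k^C/\xi_j$, \eqref{fall} gives
\[
 |\Phi_{\xi_j}(t,t')|\,|X_j(t')|\le\exp(Ck^{4/5})\,|X_j(t)|\qquad(t'\le t).
\]
Divide Duhamel's formula by $|X_j(t)|$ and apply Gronwall's inequality. The relative error is at most $\xi_j^{-1/2}\exp(Ck^{4/5})$, which proves \eqref{coherent} because $\log\xi_j\asymp k$.

\subsection{The packets}
Take a real $\varphi\in C_0^\infty$ supported in the concentric ball of half the radius of $\mathcal B$, with $\|\varphi\|=1$ and $|\hat\varphi(\omega)|\le C\exp(-|\omega|^{1/2})$. A Gevrey cutoff of order $3/2$ will do. Put $\varphi_j=\sqrt2\,\varphi\cos(\xi_jx_1)$. Let $u_j$ solve \eqref{wave} on $[0,T]$ with
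\[
 (u_j,\partial_tu_j)(t_j^-)=\bigl(q_j(t_j^-)/\xi_j,\ p_j(t_j^-)\bigr)\,\varphi_j .
\]
Let $\psi$ solve \eqref{wave} with $(\psi,\psi_t)(T)=(\varphi,0)$.

All these functions are defined by Fourier transform. The multipliers are entire functions of $\omega$ of exponential type at most $CT$. By the Paley--Wiener theorem, their supports lie in one compact subset of $\mathcal B$ when $k_0$ is large.

Write $u_j=u_j^\flat+u_j^\sharp$, where $u_j^\flat$ is the part with Fourier support in the shell $\bigl||\omega|-\xi_j\bigr|\le\xi_j^{1/2}$. The shells are disjoint. Outside its shell,
\[
 |\hat\varphi_j(\omega)|\le C\exp\bigl(-(|\omega|+\xi_j)^{1/4}/C\bigr).
\]
By \eqref{crude}, every Sobolev norm of $(u_j^\sharp,\partial_tu_j^\sharp)$ is $O(\exp(-\xi_j^{1/5}))$ on $[0,T]$. Likewise, every Sobolev norm of $(\psi,\psi_t)$ is bounded.

Set $\sigma_j=\|\nabla u_j^\flat\|^2$ and $E_j=\sigma_j+\|\partial_tu_j^\flat\|^2$. From \eqref{coherent}, \eqref{outside}, \eqref{gain} and \eqref{small},
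\begin{equation}\label{packets}
\begin{aligned}
 &E_j\le\exp(-k(j)^{6/5})&&\text{for }t<t_j^-,\\
 &E_j\asymp|X_j|^2,\quad\sigma_j=q_j^2+O(\xi_j^{-1/3})&&\text{for }t_j^-\le t\le t_j^+,\\
 &E_j\le C\rho_{k(j)}^2&&\text{for }t_j^+\le t\le T .
\end{aligned}
\end{equation}
Define
\[
 u=\beta\psi+\sum_ju_j,\qquad\sigma(t)=\|\nabla u(t)\|^2 .
\]
At time $T$ the sum has small energy. Hence there is a unique $\beta>0$ for which
\begin{equation}\label{beta}
 \sigma(T)=\sigma_* ,
\end{equation}
and it is bounded and continuous in $r$.

Since $\log\xi_j\asymp k(j)$, the first line of \eqref{packets} shows that the series converges in every Sobolev space, locally uniformly on $[0,T)$ and uniformly in $r$. In particular, the initial data belong to $C_0^\infty(\mathcal B)$.

\subsection{Closing the equation}
Set
\[
 \tilde r=\sigma-\sigma_*-|q_Y|^2-2\langle q_Y,q_Z\rangle,
\]
regarded as a function of $s$.

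\begin{lemma}\label{close}
The map $r\mapsto\tilde r$ is continuous from $\mathcal K$ into itself.
\end{lemma}

\begin{proof}
Put $U=\beta\psi+\sum u_j^\sharp$. Then
\[
 \sigma=\sum_j\sigma_j+G,\qquad G=\|\nabla U\|^2+2\Bigl\langle\nabla U,\sum_j\nabla u_j^\flat\Bigr\rangle .
\]
The function $U$ is bounded in all Sobolev norms, together with $U_t$, and $\sum u_j^\flat$ has bounded energy. Thus $G$ is uniformly Lipschitz on $[0,T]$.

Let $t$ be in stage $k$, and subtract \eqref{beta} from $\sigma(t)$. For the modes whose life has ended, $|\partial_t\sigma_j|\le C\xi_jE_j$. By \eqref{packets} and \eqref{remaining},
\[
 \sum_{t_j^+<t}|\sigma_j(t)-\sigma_j(T)|\le C\frac{k^2}{N_k}\sum_{k_0\le i\le k}N_i\rho_i^2\le Ck^2\rho_k^2 .
\]
For all the other modes, $\sum\sigma_j(T)\le k^C\rho_k^2$. Those whose life has not begun contribute less than $\rho_k^2$ at time $t$. The living modes contribute $|q_Y+q_Z|^2+O(k^CN_k^{-1/3})$. Therefore
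\[
 |\tilde r|\le k^C\rho_k^2\le\rho_k^{3/2}.
\]

Living modes not used by the current block have $|X_j|\le\rho_k$ and $\xi_j\le k^CN_k$. Hence \eqref{packets} also gives
\[
 \int\bigl(1+|\omega|/N_k\bigr)^3\bigl(|\hat u_t|^2+|\omega|^2|\hat u|^2\bigr)\,d\omega\le C .
\]
Differentiating $\sigma$ three times by means of \eqref{wave}, we get $|\partial_t^i\sigma|\le CN_k^i$ for $i\le3$. The regularity of $h$ and $Z$ then gives $|\tilde r'''|\le CN_k^3$. Interpolation on intervals of length $1/N_k$ yields $|\tilde r'|\le N_k$ and $|\tilde r''|\le N_k^2$ for large $k_0$. Thus $\tilde r\in\mathcal K$.

Continuity follows from that of $(Z,h)$, $\beta$ and the propagators, together with the uniform convergence of the series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Schauder--Tychonoff theorem there is $r\in\mathcal K$ with $\tilde r=r$. The last line of \eqref{shadow} then reads $c=m_*(\sigma-\sigma_*)=m(\|\nabla u\|^2)$. Hence $u$ solves \eqref{K}. It is smooth in space and supported in $\mathcal B$, and differentiating the equation shows that it is smooth in time.

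By \eqref{packets}, $\sum E_j\le C\eps+o(1)$ as $k_0\to\infty$, where this constant $C$ depends only on $m$ and $\sigma_*$. Also $\|U_t\|=o(1)$, because $\psi_t(T)=0$ and $T\to0$. Therefore
\[
 \|u_t\|^2+\|\nabla u\|^2\le\sigma_*+C\eps+o(1).
\]
Choosing first $\eps$ small and then $k_0$ large gives \eqref{loc} and $T<T_0$, also after the normalization of time is undone.

At every time in stage $k$, some mode of the current block has $|X_j|\ge1/C$. Its shell carries a fixed amount of energy at frequencies $\asymp N_k$, and the contribution of $U$ there is negligible. Thus $\|u_t\|_{H^\alpha}+\|\nabla u\|_{H^\alpha}\ge c_\alpha N_k^\alpha$, and \eqref{rate} follows from \eqref{remaining}.
\end{proof}

\section{What is and is not proved}

The two halves of the argument are independent. Sections~\ref{sec:itin}--\ref{sec:waves} apply to any smooth positive $m$ that has a ladder over a positive background. Analyticity of $m$ enters only in Section~\ref{sec:ladder}. We do not know from this argument whether Corollary~\ref{cor}(b) holds for all smooth nonlinearities.

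No estimate of the splitting of separatrices and no numerical computation is needed. The step $\lambda-1$ may be extremely small, but it is fixed before the cascade begins, and any $\lambda>1$ makes the durations summable.

The data are smooth, but the construction does not place them in a Gevrey class: the packet of frequency $N$ is only shown to start below $\exp(-c(\log N)^{6/5})$. They are obtained from a fixed point theorem, and we make no claim that the blow-up is stable or typical.

\begin{thebibliography}{99}\small
\bibitem{AP} A. Arosio, S. Panizzi, On the well-posedness of the Kirchhoff string, \emph{Trans. Amer. Math. Soc.} 348 (1996).
\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia, E. Haus, Effective chaos for the Kirchhoff equation on tori, arXiv preprint (2023).
\bibitem{Be} S. Bernstein, Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 4 (1940).
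\bibitem{CR} R. C. Churchill, D. L. Rod, Pathology in dynamical systems III: analytic Hamiltonians, \emph{J. Differential Equations} 37 (1980).
\bibitem{CG} J. Cresson, C. Guillet, Hyperbolicity versus partial-hyperbolicity and the transversality-torsion phenomenon, arXiv:math/0601701.
\bibitem{DS} P. D'Ancona, S. Spagnolo, A class of nonlinear hyperbolic problems with global solutions, \emph{Arch. Rational Mech. Anal.} 124 (1993).
\bibitem{DLS} A. Delshams, R. de la Llave, T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, \emph{Adv. Math.} 217 (2008).
\bibitem{Ea} M. S. P. Eastham, \emph{The Spectral Theory of Periodic Differential Equations}, Scottish Academic Press, 1973.
\bibitem{GT08} V. Gelfreich, D. Turaev, Unbounded energy growth in Hamiltonian systems with a slowly varying parameter, \emph{Comm. Math. Phys.} 283 (2008).
\bibitem{GT17} V. Gelfreich, D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, \emph{Comm. Math. Phys.} 353 (2017); arXiv:1406.2945.
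\bibitem{GGroad} M. Ghisi, M. Gobbino, A road map to the blow-up for a Kirchhoff equation with external force, arXiv:2211.06711.
\bibitem{GG} M. Ghisi, M. Gobbino, Billiards, refraction, and blow-up for Kirchhoff equations, arXiv:2609.14502.
\bibitem{GH} J. M. Greenberg, S. C. Hu, The initial value problem for a stretched string, \emph{Quart. Appl. Math.} 38 (1980).
\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.
\bibitem{Le} L. M. Lerman, Hamiltonian systems with loops of a separatrix of a saddle-center, \emph{Selecta Math. Soviet.} 10 (1991).
\bibitem{Ma} R. Manfrin, On the global solvability of Kirchhoff equation for non-analytic initial data, \emph{J. Differential Equations} 211 (2005).
\bibitem{Moe} R. Moeckel, Generic drift on Cantor sets of annuli, \emph{Contemp. Math.} 292 (2002).
\bibitem{Mos} J. Moser, The analytic invariants of an area-preserving mapping near a hyperbolic fixed point, \emph{Comm. Pure Appl. Math.} 9 (1956).
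\bibitem{Ni} K. Nishihara, On a global solution of some quasilinear hyperbolic equation, \emph{Tokyo J. Math.} 7 (1984).
\bibitem{Pa} K. J. Palmer, Exponential dichotomies and transversal homoclinic points, \emph{J. Differential Equations} 55 (1984).
\bibitem{Po} S. I. Pohozaev, The Kirchhoff quasilinear hyperbolic equation, \emph{Differ. Uravn.} 21 (1985).
\bibitem{SSTC} L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev, L. O. Chua, \emph{Methods of Qualitative Theory in Nonlinear Dynamics, Part I}, World Scientific, 1998.
\bibitem{We} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981).
\bibitem{Ya} T. Yamazaki, Global solvability for the Kirchhoff equations in exterior domains of dimension three, \emph{J. Differential Equations} 210 (2005).
\end{thebibliography}

\end{document}
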